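\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.3in]{geometry}

\title{Diophantine definitions of integrality at infinitely many primes\footnote{\texttt{MSC classification:} 11U05, 11G05, 14G05, 11P32}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\OO}{\mathcal{O}}
\newcommand*{\fp}{\mathfrak{p}}
\newcommand*{\Hur}{H^1_{\mathrm{ur}}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\veps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
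\newtheorem*{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Q$ has Diophantine subrings in which infinitely many primes are not invertible. This answers a question raised by Poonen in 2004.

First, for a large class of cubic polynomials $f$, the ring obtained from $\Z$ by inverting the primes $p$ for which $f$ has a root in $\Q_p$ is Diophantine in $\Q$. Second, the set of inverted primes of a Diophantine subring can have arbitrarily small density. Third, both statements hold over every number field. All the results are unconditional.
\end{abstract}

\section{Introduction and statement of the results}

\paragraph{Diophantine sets.}
Let $K$ be a number field. A set $X\subset K$ is \emph{Diophantine in $K$} if it is the projection to the first coordinate of the set of solutions in $K^n$ of a system of polynomial equations over $K$. If $X$ and $Y$ are Diophantine, then so are $X\cup Y$, $X\cap Y$, $X\pm Y=\{x\pm y: x\in X,\ y\in Y\}$ and $XY=\{xy : x\in X,\ y\in Y\}$. For a set $S$ of finite primes of $K$ we write
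\begin{equation*}
\OO_{K,S}=\{x\in K : v_\fp(x)\geq 0\text{ for all }\fp\notin S\}.
\end{equation*}
For $K=\Q$ this is $\Z[S^{-1}]$, and every subring of $\Q$ has this form. Density always means natural density.

If $\Z$ were Diophantine in $\Q$, every question about integral points would be a question about rational points. A conjecture of Mazur \cite{mazur} predicts that it is not. One therefore asks how close to $\Z$ a Diophantine subring of $\Q$ can be.

Integrality at one prime is a Diophantine condition. This goes back to J.~Robinson \cite{robinson} and Rumely \cite{rumely}; see \cite[Chapter~4]{shlapentokh}. Hence
\begin{equation}\label{semilocal}
\OO_{K,S}\text{ is Diophantine in }K\text{ if $S$ omits only finitely many primes.}
\end{equation}
Uniform versions of \eqref{semilocal} led to Poonen's universal-existential definition of $\Z$ in $\Q$ \cite{poonen_ae}, to Koenigsmann's universal definition \cite{koenigsmann}, and to Park's extension of the latter to number fields \cite{park}. Over global function fields Shlapentokh has imposed integrality at infinitely many primes \cite[Chapter~10]{shlapentokh}, but her method depends on the Frobenius map.

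Poonen \cite[Section~6]{poonen_sums} asked whether any subring of $\Q$ other than those in \eqref{semilocal} can be proved to be Diophantine. He showed that a local--global principle for sums of values of rational functions, if true, would give such subrings, with $S$ of arbitrarily small density. The closest unconditional result we know is due to Eisentr\"ager, Miller, Park and Shlapentokh \cite{emps}. They constructed computably enumerable sets $S$ of lower density zero for which Hilbert's tenth problem over $\Z[S^{-1}]$ is Turing equivalent to that over $\Q$. Their construction does not give a Diophantine definition of the ring. As far as we know, \eqref{semilocal} has remained the only source of such definitions.

In this paper we answer Poonen's question, and prove his conditional conclusion without any hypothesis.

\paragraph{Subrings.}
For $f\in\Z[x]$ let $S_K(f)$ be the set of finite primes $\fp$ of $K$ such that $f$ has a root in $K_\fp$.

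\begin{theorem}\label{ringthm}
Let $f\in\Z[x]$ be a monic irreducible cubic whose discriminant is congruent to $2$ modulo $3$. Let $K$ be a number field, and let $S=S_K(f)$. Then $\OO_{K,S}$ is Diophantine in $K$.
\end{theorem}

For $K=\Q$ the primes outside $S$ have density $1/3$. For instance, $x^3+x+1$ has discriminant $-31$, and it has no root in $\Q_p$ exactly when $p=2u^2+uv+4v^2$ for some integers $u,v$. So the rational numbers whose denominators are divisible by none of these primes $2,5,7,19,41,59,\dotsc$ form a Diophantine set.

Several cubics can be used at once.

\begin{theorem}\label{densitythm}
For every number field $K$ and every $\veps>0$ there is a computable set $S$ of primes of $K$, of density less than $\veps$, such that $\OO_{K,S}$ is Diophantine in $K$.
\end{theorem}

\begin{corollary}\label{htpcor}
For the sets $S$ of Theorems~\ref{ringthm} and~\ref{densitythm}, Hilbert's tenth problems over $\OO_{K,S}$ and over $K$ are many-one equivalent.
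\end{corollary}

\paragraph{Rational points.}
For an invertible element $\alpha$ of an \'etale algebra of degree $3$ over a field, put
\begin{equation*}
\Phi(\alpha)=\frac{\Tr(\alpha)^3}{\Nm(\alpha)}.
\end{equation*}
The values of $\Phi$ on $L=\Q[x]/(f)$ are integral at every prime outside $S_\Q(f)$, for the simple reason that the conjugates of $\alpha$ have the same absolute value there. The idea of filling up a subring with the values of such a function is Poonen's \cite{poonen_sums}. The difficulty is to reach every integer with a bounded number of values, and the next result overcomes it.

\begin{theorem}\label{diffthm}
Let $f$ be as in Theorem~\ref{ringthm}, and let $L=\Q[x]/(f)$. There is a positive integer $N$ such that for every $m\in N\Z$ the equation
\begin{equation}\label{diffeq}
\Phi(\alpha)-\Phi(\beta)=m
\end{equation}
has a solution with $\alpha,\beta\in L^\times$.
\end{theorem}

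The level sets of $\Phi$ form a pencil of plane cubics, and \eqref{diffeq} describes the fiber product of this pencil with a translate of itself. We find points on it by Swinnerton-Dyer's method \cite{css,sd}, in which one chooses a fiber whose Selmer group is as small as possible. The method normally assumes the finiteness of Tate--Shafarevich groups, and often Schinzel's hypothesis as well. For our pencil the first assumption can be replaced by a converse theorem of Castella, Grossi, Lee and Skinner \cite{cgls}, and the second by the theorem of Green, Tao and Ziegler.

Both replacements have precedents. A converse theorem produces points on cubic curves in \cite{abs}. Linear patterns of primes take the place of Schinzel's hypothesis in \cite{hsw}. Koymans and Pagano \cite{kp}, and Alp\"oge, Bhargava, Ho and Shnidman \cite{abhs}, combined descent with additive results on primes to solve Hilbert's tenth problem for rings of integers. We adjust Selmer groups one prime at a time following Mazur and Rubin \cite{mr_twists}, and we use primes that are invisible to the descent as in \cite{mr_stability,abhs}.

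Sections~\ref{sec_analytic} and~\ref{sec_algebraic} state the results that we quote. Section~\ref{sec_pencil} studies the pencil over local fields. Theorem~\ref{diffthm} is proved in Section~\ref{sec_points}, and the results on subrings are deduced from it in Section~\ref{sec_rings}. Two Galois-theoretic lemmas are postponed to Section~\ref{sec_galois}. The last section lists some open problems.

\section{Analytic tools}\label{sec_analytic}

Two deep theorems enter the proof. The first one supplies primes.

\begin{lemma}[Green--Tao--Ziegler theorem, \cite{gt_linear}, Corollary~1.9, with \cite{gt_mobius,gtz}]\label{gtz}
Let $\ell_0,\dotsc,\ell_k\colon\Z^2\to\Z$ be affine-linear functions whose linear parts are pairwise non-proportional and are all positive at some common point. Suppose that for every prime $p$ there is a point of $\Z^2$ at which no $\ell_i$ is divisible by $p$. Then there are infinitely many points of $\Z^2$ at which all the $\ell_i$ are positive primes.
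\end{lemma}

The second one supplies rational points. We write $G_F$ for the absolute Galois group of a field $F$, and $\omega\colon G_\Q\to\F_3^\times=\{\pm1\}$ for the cyclotomic character modulo $3$. For a character $\theta\colon G_\Q\to\{\pm 1\}$, let $\F_3(\theta)$ be the group $\F_3$ on which $G_\Q$ acts through $\theta$. We state the theorem only for the prime $3$.

\begin{lemma}[\cite{cgls}, Theorem~E]\label{converse}
Let $E/\Q$ be an elliptic curve that has good reduction at $3$ and admits an isogeny with kernel $\F_3(\theta)$. Suppose that the restriction of $\theta$ to $G_{\Q_3}$ is neither $1$ nor $\omega$. If $\Sel_{3^\infty}(E/\Q)$ has $\Z_3$-corank $1$, then $L(E,s)$ has a simple zero at $s=1$, and $E(\Q)$ has rank $1$.
\end{lemma}

\section{Algebraic tools}\label{sec_algebraic}

In this section $M$ is a $G_\Q$-module of order $3$, and $M^*=\Hom(M,\mu_3)$. The restriction of a global cohomology class $\eta$ to $\Q_p$ is denoted by $\eta_p$, and $\Hur$ is the subgroup of unramified classes. Modules of odd order have trivial $H^1$ over $\R$, so the real place plays no role in the descent.

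\begin{lemma}[Tate duality, \cite{milne}, I.2.3, I.2.6, I.2.8 and I.4.10]\label{tate}
For every prime $p$ there is a perfect pairing $\langle\ ,\ \rangle_p\colon H^1(\Q_p,M)\times H^1(\Q_p,M^*)\to\F_3$, and
\begin{equation*}
\sum_p\langle\eta_p,\eta^*_p\rangle_p=0\qquad\text{for all }\eta\in H^1(\Q,M),\ \eta^*\in H^1(\Q,M^*).
\end{equation*}
If $p\neq3$ and $M$ is unramified at $p$, then $\Hur(\Q_p,M)^\perp=\Hur(\Q_p,M^*)$ and
\begin{equation}\label{euler}
\dim H^1(\Q_p,M)=\dim H^0(\Q_p,M)+\dim H^0(\Q_p,M^*).
\end{equation}
\end{lemma}

\begin{lemma}[Cassels, \cite{cassels4,cassels8}]\label{cassels}
Let $E\to E'$ be an isogeny of elliptic curves over $\Q$ with kernel $M$, so that the dual isogeny has kernel $M^*$.
\begin{enumerate}
\item[(a)] The kernels of $H^1(\Q_p,M)\to H^1(\Q_p,E)$ and of $H^1(\Q_p,M^*)\to H^1(\Q_p,E')$ are the exact annihilators of each other.
\item[(b)] If $p\neq 3$ and $E$ has good reduction at $p$, the first kernel is $\Hur(\Q_p,M)$.
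\item[(c)] If the $3$-primary part of the Tate--Shafarevich group of $E$ is finite, it carries a non-degenerate alternating pairing. In particular, it is not a non-trivial cyclic group.
\end{enumerate}
\end{lemma}

\section{A pencil of cubic curves}\label{sec_pencil}

We begin with the property of $\Phi$ that makes it detect integrality.

\begin{lemma}\label{valuation}
Let $\Lambda$ be an \'etale cubic algebra over a local field $F$ of characteristic $0$. If $\Lambda$ is a field, then $\abs{\Phi(\alpha)}\leq1$ for all $\alpha\in\Lambda^\times$. Otherwise $\Phi$ takes the value $(z+2)^3/z$ for every $z\in F^\times$, and so is unbounded.
\end{lemma}
\begin{proof}
If $\Lambda$ is a field, then $F$ is non-archimedean and the three conjugates of $\alpha$ have the same absolute value $r$. Thus $\abs{\Tr\alpha}\leq r$ and $\abs{\Nm\alpha}=r^3$. Otherwise $\Lambda=F\times\Lambda'$ with $\Lambda'$ quadratic, and we take $\alpha=(z,1)$.
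\end{proof}

From now on $f$ is as in Theorem~\ref{ringthm}, $\Delta$ is its discriminant, and $L=\Q[x]/(f)$. Let $\chi$ be the quadratic character of $\Q(\sqrt\Delta)$. We regard $\chi$ and $\omega$ both as Galois characters and as Dirichlet characters. Since $\Delta\equiv2\pmod3$, the character $\chi$ is unramified at $3$ and $\chi(3)=-1$. Therefore
\begin{equation}\label{atthree}
\text{the restriction of $\chi$ to $G_{\Q_3}$ is neither $1$ nor $\omega$.}
\end{equation}
Put $M=\F_3(\chi)$, so that $M^*=\F_3(\chi\omega)$. Neither module has a non-zero $G_\Q$-invariant.

Let $F$ be a field of characteristic $0$. A cocycle $\eta\colon G_F\to M$ defines an action of $G_F$ on the set $\F_3$ by
\begin{equation}\label{action}
g\cdot i=\chi(g)i+\eta(g),
\end{equation}
and hence an \'etale cubic $F$-algebra $\Lambda_\eta$. Up to isomorphism $\Lambda_\eta$ depends only on the class of $\eta$. The action has a fixed point exactly when $\eta$ is a coboundary, so $\Lambda_\eta$ is a field exactly when $\eta\neq0$ in $H^1(F,M)$. Every permutation of $\F_3$ has the form $i\mapsto ei+k$, where $e$ is its sign. Hence every \'etale cubic algebra whose discriminant is $\Delta$ modulo squares is some $\Lambda_\eta$. In particular, we may fix
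\begin{equation*}
\xi\in H^1(\Q,M)\setminus\{0\}\quad\text{with}\quad \Lambda_\xi\cong L.
\end{equation*}
This class is unramified at the primes not dividing $6\Delta$.

For $t\in F\setminus\{0,27\}$ let $H_t$ be the plane cubic
\begin{equation*}
(x_0+x_1+x_2)^3=t\,x_0x_1x_2.
\end{equation*}
The substitution $x_0=1$, $x_1=tw$, $x_0+x_1+x_2=-tu$ turns it into
\begin{equation}\label{weierstrass}
w^2+uw+t^{-1}w=u^3,\qquad\text{of discriminant }(t-27)/t^4.
\end{equation}
So $H_t$ is smooth. For $i\in\F_3$ let $P_i\in H_t(F)$ be the point where $x_i=x_0+x_1+x_2=0$. We take $P_0$, which is the point at infinity of \eqref{weierstrass}, as the origin. Let $E_t$ be the quadratic twist of $H_t$ by $\chi$. Its group of geometric points is $H_t(\overline F)$ with the Galois action $g*Q=\chi(g)\,g(Q)$.

\begin{lemma}\label{torsor}
The map $i\mapsto P_i$ embeds $M$ in $E_t$. A class $\eta\in H^1(F,M)$ becomes zero in $H^1(F,E_t)$ if and only if
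\begin{equation}\label{twisted}
\Tr(\alpha)^3=t\Nm(\alpha)
\end{equation}
has a non-zero solution $\alpha\in\Lambda_\eta$.
\end{lemma}
\begin{proof}
Let a permutation $\pi$ of $\F_3$ act on $H_t$ by moving the $i$'th coordinate to position $\pi(i)$. It sends $P_i$ to $P_{\pi(i)}$. The fixed points of the shift $i\mapsto i+1$ in the plane are $(1:\zeta:\zeta^2)$ with $\zeta^3=1$. None of them is on $H_t$, because $t\neq0,27$. So the shift is a translation of order $3$, and $P_i=iP_1$. The permutation $i\mapsto-i$ is a non-trivial involution fixing the origin, so it acts as $-1$. Thus $i\mapsto ei+k$ acts as $Q\mapsto eQ+P_k$. Since $g*P_i=P_{\chi(g)i}$, the first claim follows.

The three homomorphisms $\Lambda_\eta\to\overline F$ identify the projective curve \eqref{twisted} with $H_t$ over $\overline F$. Under this identification $g\in G_F$ acts on the points of \eqref{twisted} by its usual action on $H_t$, followed by the permutation \eqref{action}. That is, it acts by $Q\mapsto g*Q+P_{\eta(g)}$. An $F$-rational point is therefore a point $Q$ such that $P_{\eta(g)}=Q-g*Q$ for all $g$. Such a point exists exactly when $\eta$ is a coboundary in $E_t$.
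\end{proof}

For $t\in\Q_p\setminus\{0,27\}$ define
\begin{equation*}
W_p(t)=\ker\bigl(H^1(\Q_p,M)\to H^1(\Q_p,E_t)\bigr).
\end{equation*}
Call a prime $p\nmid6\Delta$ \emph{silent} if $p\equiv1\pmod3$ and $\chi(p)=-1$. As $\chi\neq1,\omega$, there are infinitely many silent primes.

\begin{lemma}\label{local}
Let $p$ be a prime.
\begin{enumerate}
\item[(a)] The group $W_p(t)$ is a locally constant function of $t\in\Q_p\setminus\{0,27\}$.
\item[(b)] We have $W_p(t)=\Hur(\Q_p,M)$ if $p\nmid 6\Delta$ and both $t$ and $t-27$ are $p$-adic units. If $p$ is silent, the same holds for every $t$.
\item[(c)] Suppose $p\nmid6\Delta$ and $p\equiv2\pmod3$. Then $H^1(\Q_p,M)$ and $H^1(\Q_p,M^*)$ are one-dimensional, and
\begin{align*}
W_p(p^{-2})&=0&&\text{if }\chi(p)=1,\\
W_p\bigl(27/(1+p^4)\bigr)&=H^1(\Q_p,M)&&\text{if }\chi(p)=-1.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix one of the finitely many classes $\eta\in H^1(\Q_p,M)$. The curves \eqref{twisted} form a smooth projective family over $t\neq0,27$. The set of $t\in\Q_p\setminus\{0,27\}$ for which the fiber has a $\Q_p$-point is open by the implicit function theorem, and relatively closed by the compactness of $\mathbb{P}^2(\Q_p)$. By Lemma~\ref{torsor} this is the set of $t$ with $\eta\in W_p(t)$.

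(b) In the first case $H_t$ has good reduction by \eqref{weierstrass}. So does its unramified twist $E_t$, and Lemma~\ref{cassels}(b) applies. If $p$ is silent, Frobenius acts as $-1$ on both $M$ and $M^*$, and $H^1(\Q_p,M)=0$ by \eqref{euler}.

(c) Frobenius acts trivially on exactly one of $M$ and $M^*$, so Lemma~\ref{tate} gives the dimensions. If $\eta\neq0$, then $\Lambda_\eta$ is a field, and by Lemma~\ref{valuation} equation \eqref{twisted} has no non-zero solution for $t=p^{-2}$. Hence $W_p(p^{-2})=0$.

Now suppose $\chi(p)=-1$. Then $\chi=\omega$ on $G_{\Q_p}$. The field $\Q_p(\sqrt[3]{p})$ has discriminant $-3$ modulo squares, so it is $\Lambda_\eta$ for some $\eta\neq0$. Its element $1+p\sqrt[3]{p}$ has trace $3$ and norm $1+p^4$. Thus $W_p(27/(1+p^4))$ contains $\eta$, and is the whole group.
\end{proof}

\section{Rational points on two fibers}\label{sec_points}

To solve \eqref{diffeq} we need a rational number $T$ such that the cubics $\Phi=T$ and $\Phi=T+m$ both have rational points. The Selmer group of $E_T$ is governed by the primes at which $T$ or $T-27$ is not a unit, and by Lemma~\ref{local}(b) the silent ones have no effect. So we first prescribe $T$ at finitely many primes, in such a way that $\xi$ spans the Selmer group. We then arrange that all the remaining bad primes of $E_T$ and $E_{T+m}$ are silent. The two pencils have five singular parameters between them, namely $\infty$, $0$, $27$, $-m$ and $27-m$. All five are rational, so the last step needs only prime values of linear forms.

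\begin{definition}
A \emph{template} $\tau$ consists of a finite set $\Sigma$ of primes, containing those that divide $6\Delta$, and of numbers $t_p\in\Q_p\setminus\{0,27\}$ for $p\in\Sigma$. Put $W_p^\tau=W_p(t_p)$ for $p\in\Sigma$, and $W_p^\tau=\Hur(\Q_p,M)$ for $p\notin\Sigma$. Define
\begin{align*}
\Sel(\tau)&=\{\eta\in H^1(\Q,M):\eta_p\in W_p^\tau\text{ for all }p\},&
A(\tau)&=\prod_{p\in\Sigma}p^{v_p(t_p)},\\
\Sel^*(\tau)&=\{\eta^*\in H^1(\Q,M^*):\eta^*_p\in (W_p^\tau)^\perp\text{ for all }p\},&
B(\tau)&=\prod_{p\in\Sigma}p^{v_p(t_p-27)}.
\end{align*}
The template is \emph{balanced} if $t_3$ is a $3$-adic unit and, for every $p\mid6\Delta$, both $t_p/A(\tau)$ and $(t_p-27)/B(\tau)$ are squares in $\Q_p$.
\end{definition}

The groups $\Sel(\tau)$ and $\Sel^*(\tau)$ consist of classes unramified outside $\Sigma$, so they are finite.

\begin{lemma}\label{seed}
There is a balanced template $\tau$ with $\Sel(\tau)=\F_3\xi$ and $\Sel^*(\tau)=0$.
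\end{lemma}
\begin{proof}
The algebra $L\otimes\R$ is not a field. Neither is $L\otimes\Q_3$, because Frobenius at $3$ acts on the roots of $f$ as a transposition. By Lemma~\ref{valuation}, $\Phi$ takes arbitrarily large positive values on the first algebra, and the value $-1$ on the second. Weak approximation gives $\alpha_0\in L^\times$ such that $T_0=\Phi(\alpha_0)$ is a $3$-adic unit and $T_0>27$.

Let $\Sigma$ consist of the primes that divide $6\Delta$ and the primes at which $T_0$ or $T_0-27$ is not a unit. Put $t_p=T_0$ for all $p\in\Sigma$. For this template $A(\tau)=T_0$ and $B(\tau)=T_0-27$, so it is balanced. Moreover $\xi\in\Sel(\tau)$, by Lemma~\ref{torsor} at the primes in $\Sigma$, and because $\xi$ is unramified at the others.

We now add primes $q$ to $\Sigma$ one at a time, with $t_q=q^{-2}$ or $t_q=27/(1+q^4)$. The pair $\bigl(v_q(t_q),v_q(t_q-27)\bigr)$ is $(-2,-2)$ in the first case and $(0,4)$ in the second. So $A(\tau)$ and $B(\tau)$ change by rational squares, and the template stays balanced.

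\textbf{Step 1:} Suppose there is a class $\eta\in\Sel(\tau)\setminus\F_3\xi$. By Lemma~\ref{chebotarev} below there is a prime $q\notin\Sigma$ with
\begin{equation*}
q\equiv2\pmod3,\qquad\chi(q)=1,\qquad\eta_q\neq0,\qquad\xi_q=0.
\end{equation*}
Add it with $t_q=q^{-2}$. By Lemma~\ref{local}(c) the local condition at $q$ becomes $0$. The new Selmer group is a subgroup of the old one that contains $\xi$ but not $\eta$. After finitely many such additions we have $\Sel(\tau)=\F_3\xi$.

\textbf{Step 2:} Suppose that $\Sel(\tau)=\F_3\xi$ and that there is a non-zero $\eta^*\in\Sel^*(\tau)$. By Lemma~\ref{chebotarev}, applied with the character $\chi\omega$, there is a prime $q\notin\Sigma$ with
\begin{equation*}
q\equiv2\pmod3,\qquad\chi(q)=-1,\qquad\eta^*_q\neq0.
\end{equation*}
Add it with $t_q=27/(1+q^4)$, and call the new template $\tau'$. By Lemma~\ref{local}(c) we have $W_q^{\tau'}=H^1(\Q_q,M)$, whose annihilator is $0$. Hence $\Sel^*(\tau')$ is a subgroup of $\Sel^*(\tau)$ that does not contain $\eta^*$.

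Clearly $\Sel(\tau)\subset\Sel(\tau')$. Conversely, let $\eta\in\Sel(\tau')$. Then $\langle\eta_p,\eta_p^*\rangle_p=0$ for all $p\neq q$, and so also for $p=q$ by Lemma~\ref{tate}. The pairing at $q$ is a perfect pairing of one-dimensional spaces, and $\eta_q^*\neq0$. Thus $\eta_q=0$, and $\eta\in\Sel(\tau)$. So $\Sel(\tau')=\F_3\xi$, and after finitely many such additions the dual Selmer group is zero.
\end{proof}

For the rest of the section fix a template $\tau=(\Sigma,(t_p))$ as in Lemma~\ref{seed}, and write $A=A(\tau)$ and $B=B(\tau)$. Choose $e\geq1$ so large that, for every $p\in\Sigma$ and every $t$ in
\begin{equation*}
U_p=t_p+p^e\Z_p,
\end{equation*}
the numbers $t/t_p$ and $(t-27)/(t_p-27)$ are squares of $p$-adic units, and $W_p(t)=W_p(t_p)$. This is possible by Lemma~\ref{local}(a).

\begin{lemma}\label{criterion}
Let $T\in\Q$ lie in $U_p$ for every $p\in\Sigma$. Suppose that $T$ and $T-27$ are units at every prime outside $\Sigma$ that is not silent. Then $T=\Phi(\alpha)$ for some $\alpha\in L^\times$.
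\end{lemma}
\begin{proof}
Let $E=E_T$ and $E'=E/M$. By the choice of $U_p$ and by Lemma~\ref{local}(b), we have $W_p(T)=W_p^\tau$ for every prime $p$. Consider the exact sequence $0\to M\to E[3]\to M^*\to0$. Since $M$ and $M^*$ have no non-zero invariants, $E(\Q)[3]=0$, and the sequence
\begin{equation*}
0\to H^1(\Q,M)\to H^1(\Q,E[3])\to H^1(\Q,M^*)
\end{equation*}
is exact.

Let $c\in\Sel_3(E/\Q)$. Its image in $H^1(\Q,M^*)$ vanishes in every $H^1(\Q_p,E')$, so by Lemma~\ref{cassels}(a) that image lies in $\Sel^*(\tau)=0$. Hence $c$ comes from $H^1(\Q,M)$. As $c$ vanishes in every $H^1(\Q_p,E)$, it comes from $\Sel(\tau)$. Conversely, $\Sel(\tau)$ maps into $\Sel_3(E/\Q)$. Therefore $\Sel_3(E/\Q)$ has order $3$ and is generated by the image of $\xi$.

Because $E(\Q)[3]=0$, the group $\Sel_3(E/\Q)$ is the $3$-torsion subgroup of $\Sel_{3^\infty}(E/\Q)$. The latter is therefore either $\Q_3/\Z_3$ or a non-trivial finite cyclic group. If it were finite, it would equal the $3$-primary part of the Tate--Shafarevich group, contrary to Lemma~\ref{cassels}(c). So it has corank $1$.

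The number $T$ is a $3$-adic unit, and hence so is $T-27$. By \eqref{weierstrass}, and since $\chi$ is unramified at $3$, the curve $E$ has good reduction at $3$. In view of \eqref{atthree}, Lemma~\ref{converse} shows that $E(\Q)$ has rank $1$. The injection $E(\Q)/3E(\Q)\to\Sel_3(E/\Q)$ is then onto, so $\xi$ vanishes in $H^1(\Q,E)$. Lemma~\ref{torsor} gives a non-zero $\alpha\in L$ with $\Tr(\alpha)^3=T\Nm(\alpha)$, and $\Nm(\alpha)\neq0$ because $L$ is a field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diffthm}]
Let $N=\prod_{p\in\Sigma}p^e$. The case $m=0$ is trivial, and exchanging $\alpha$ with $\beta$ changes the sign of $m$. So let $m$ be a positive multiple of $N$. Note that $U_p+m=U_p$ for all $p\in\Sigma$.

Fix a silent prime $b_0\notin\Sigma$. For $p\in\Sigma$ the number $b_0t_p/A$ is a $p$-adic unit. By the Chinese remainder theorem there is an integer $a_0$ such that $Aa_0/b_0\in U_p$ for all $p\in\Sigma$. Let $h$ be a power of $N$, and for $(x,y)\in\Z^2$ put
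\begin{equation*}
a=a_0+hx,\qquad b=b_0+hy,\qquad T=Aa/b.
\end{equation*}
Take $h$ so large that, for all $(x,y)\in\Z^2$ and all $p\in\Sigma$, the number $T$ lies in $U_p$ and $b/b_0$ is the square of a $p$-adic unit. Then $T+m$ lies in $U_p$ as well. Consider the five functions
\begin{equation}\label{forms}
\ell_0=b,\quad \ell_1=\frac{bT}{A},\quad \ell_2=\frac{b(T-27)}{B},\quad
\ell_3=\frac{b(T+m)}{A},\quad \ell_4=\frac{b(T+m-27)}{B}.
\end{equation}
Since $bT=Aa$, they are affine-linear in $(x,y)$, with coefficients in $\Z[\Sigma^{-1}]$. By the definitions of $A$, $B$ and $U_p$, their values on $\Z^2$ are units at every $p\in\Sigma$. So these values are integers coprime to $N$.

We check the hypotheses of Lemma~\ref{gtz}. Up to positive factors the linear parts of \eqref{forms} are
\begin{equation*}
y,\qquad Ax,\qquad Ax-27y,\qquad Ax+my,\qquad Ax+(m-27)y.
\end{equation*}
They are pairwise non-proportional because $m$ is positive and even. They are all positive when $Ax>27y>0$. No prime in $\Sigma$ divides any value. If $p\notin\Sigma$, then $p\geq5$, and $A$, $B$ and $h$ are $p$-adic units. We can thus choose $(x,y)$ so that $b\equiv1\pmod p$ and $Aa$ avoids the residues $0$, $27$, $-m$ and $27-m$. Then $p$ divides no $\ell_i$.

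Hence there is a point $(x,y)$ at which $\ell_0,\dotsc,\ell_4$ are positive primes outside $\Sigma$. We claim that they are silent. Let $p\mid6\Delta$. Since the template is balanced,
\begin{equation*}
\frac{\ell_1}{b_0}=\frac{b}{b_0}\cdot\frac{T}{t_p}\cdot\frac{t_p}{A}
\qquad\text{and}\qquad
\frac{\ell_2}{b_0}=\frac{b}{b_0}\cdot\frac{T-27}{t_p-27}\cdot\frac{t_p-27}{B}
\end{equation*}
are squares of $p$-adic units. The same holds for $\ell_0/b_0$, and, with $T+m$ in place of $T$, for $\ell_3/b_0$ and $\ell_4/b_0$. So each $\ell_i/b_0$ is a square modulo $12\abs{\Delta}$. The conductors of $\chi$ and $\omega$ divide this modulus. Therefore $\chi(\ell_i)=\chi(b_0)=-1$ and $\omega(\ell_i)=\omega(b_0)=1$, which proves the claim.

Finally,
\begin{equation*}
T=\frac{A\ell_1}{\ell_0},\qquad T-27=\frac{B\ell_2}{\ell_0},\qquad
T+m=\frac{A\ell_3}{\ell_0},\qquad T+m-27=\frac{B\ell_4}{\ell_0}.
\end{equation*}
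Thus Lemma~\ref{criterion} applies to both $T+m$ and $T$. It gives $\alpha,\beta\in L^\times$ with $\Phi(\alpha)=T+m$ and $\Phi(\beta)=T$.
\end{proof}

\section{Diophantine subrings}\label{sec_rings}

Theorem~\ref{diffthm} gives a Diophantine set that contains $\Z$ and has no unwanted denominators. One more value of $\Phi$ then produces all the wanted denominators. No descent over $K$ is needed, since the solutions over $\Q$ are also solutions over $K$.

\begin{proof}[Proof of Theorem~\ref{ringthm}]
Let $D\subset K$ be the set of values of $\Phi$ on the invertible elements of the $K$-algebra $K[x]/(f)$. The trace and the norm of $\alpha$ are polynomials in its three coordinates, and
\begin{equation*}
t\in D\iff \exists\,\alpha\in K[x]/(f),\ \exists\,w\in K:\quad w\Nm(\alpha)=1,\quad t=w\Tr(\alpha)^3.
\end{equation*}
So $D$ is Diophantine in $K$. If $\fp\notin S$, then $K_\fp[x]/(f)$ is a field. Hence $D\subset\OO_{K,S}$ by Lemma~\ref{valuation}. Also, $D$ contains $\Phi(L^\times)$.

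Let $N$ be as in Theorem~\ref{diffthm}, let $\gamma_1,\dotsc,\gamma_n$ be a $\Z$-basis of the ring of integers $\OO_K$, and put
\begin{equation*}
X=D-D+\{0,1,\dotsc,N-1\},\qquad Y=\gamma_1X+\dotsb+\gamma_nX.
\end{equation*}
These sets are Diophantine. By Theorem~\ref{diffthm} we have $\Z\subset X$, and therefore $\OO_K\subset Y\subset\OO_{K,S}$. It remains to show that
\begin{equation*}
\OO_{K,S}=Y+YD.
\end{equation*}

The right side is contained in the left. Let $z\in\OO_{K,S}$. The finitely many primes $\fp$ with $v_\fp(z)<0$ lie in $S$, so by Lemma~\ref{valuation} the function $\Phi$ is unbounded on $(K_\fp[x]/(f))^\times$ for each of them. Weak approximation gives $\delta\in D$ with $v_\fp(\delta)\leq v_\fp(z)$ at all these primes. The fractional ideal $\OO_K+\OO_K\delta$ has valuation $\min(0,v_\fp(\delta))\leq v_\fp(z)$ at every prime $\fp$, so it contains $z$. Thus $z\in Y+YD$.
\end{proof}

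\begin{proof}[Proof of Theorem~\ref{densitythm}]
Choose $k$ with $(2/3)^k<\veps$. Apply Lemma~\ref{disjoint} below $k$ times, starting with the Galois closure of $K$ and adjoining the new splitting field each time. We obtain cubics $f_1,\dotsc,f_k$ as in Theorem~\ref{ringthm} such that the Galois group of $f_1\dotsb f_k$ over $K$ is the full product of $k$ symmetric groups on three letters.

Let $S=S_K(f_1)\cap\dotsb\cap S_K(f_k)$. This set is computable. Four of the six permutations of three letters have a fixed point, so $S$ has density $(2/3)^k$ by the Chebotarev density theorem. The ring $\OO_{K,S}$ is the intersection of the rings $\OO_{K,S_K(f_i)}$, each of which is Diophantine by Theorem~\ref{ringthm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{htpcor}]
A system of equations over $\OO_{K,S}$ becomes a system over $K$ when we add, for each unknown, the equations that define $\OO_{K,S}$. The opposite reduction is standard. One writes each unknown as a fraction, and uses that the set of non-zero elements of $\OO_{K,S}$ is Diophantine over that ring \cite[Proposition~2.2.4]{shlapentokh}.
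\end{proof}

\section{Galois-theoretic lemmas}\label{sec_galois}

The first lemma provides the auxiliary primes in the proof of Lemma~\ref{seed}.

\begin{lemma}\label{chebotarev}
Let $\theta$ be $\chi$ or $\chi\omega$, and let $\eta_1,\dotsc,\eta_k\in H^1(\Q,\F_3(\theta))$ be linearly independent. Then there are infinitely many primes $q\equiv2\pmod3$ with $\theta(q)=1$ such that $\eta_1$ has non-zero restriction to $\Q_q$, while $\eta_2,\dotsc,\eta_k$ restrict to zero.
\end{lemma}
\begin{proof}
Let $G_1=\ker\theta$ and $G_2=G_1\cap\ker\omega$. Since $\theta\neq1,\omega$, these subgroups have index $2$ and $4$ in $G_\Q$. On $G_1$ the classes $\eta_i$ are homomorphisms, and together they give a homomorphism $\rho\colon G_1\to\F_3^k$. Restriction from $G_\Q$ to $G_2$ is injective on $H^1$, because the index is prime to $3$. So the $\eta_i$ remain independent on $G_2$, and $\rho(G_2)=\F_3^k$.

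It follows that $\rho$ maps the coset $G_1\setminus G_2$ onto $\F_3^k$ too. Choose $g$ in this coset with $\rho(g)=(1,0,\dotsc,0)$. Then $\theta(g)=1$ and $\omega(g)=-1$. Take a finite Galois extension of $\Q$ through whose Galois group $\theta$, $\omega$ and cocycles representing the $\eta_i$ all factor. Every prime that is unramified in this extension and has Frobenius conjugate to $g$ is as required. There are infinitely many such primes by the Chebotarev density theorem.
\end{proof}

The second lemma provides the independent cubics in the proof of Theorem~\ref{densitythm}.

\begin{lemma}\label{disjoint}
For every finite Galois extension $F/\Q$ there is a cubic as in Theorem~\ref{ringthm} whose splitting field has degree $6$ and is linearly disjoint from $F$.
\end{lemma}
\begin{proof}
For odd $n$ the polynomial $x^3+x+n$ is irreducible modulo $2$. Its discriminant $\Delta_n=-4-27n^2$ is congruent to $2$ modulo $3$, and so is not a square. Hence its splitting field $F_n$ has degree $6$.

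Let $p\equiv1\pmod3$ be a prime unramified in $F$. Since $-3$ is a square modulo $p$, the polynomial $4+27n^2$ has a simple root modulo $p$. We can therefore choose an odd $n$ with $v_p(\Delta_n)=1$, and then $p$ ramifies in $\Q(\sqrt{\Delta_n})$. Every subfield of $F_n$ that is Galois over $\Q$, other than $\Q$ itself, contains $\Q(\sqrt{\Delta_n})$. The field $F\cap F_n$ is Galois and unramified at $p$, so it is $\Q$. Galois extensions with trivial intersection are linearly disjoint.
\end{proof}

\section{Problems and remarks}

\begin{itemize}
\item
The hypothesis $\Delta\equiv2\pmod3$ serves two purposes. It guarantees that $\chi\neq1,\omega$, which the descent needs, and it allows us to apply Lemma~\ref{converse}. With a converse theorem free of local conditions at $3$, one could drop the requirement that $t_3$ be a unit. The same proof would then cover every irreducible cubic for which neither $\Delta$ nor $-3\Delta$ is a square.

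\item
We expect the degree of $f$ to be irrelevant. The following statement is suggested by the local--global questions in \cite{poonen_sums}.

\begin{conjecture}
For every number field $K$ and every non-constant $f\in\Z[x]$, the ring $\OO_{K,S_K(f)}$ is Diophantine in $K$.
\end{conjecture}

\item
Our results do not decide whether $\Z$ is Diophantine in $\Q$, and neither would the conjecture. In any finite intersection of these rings, the primes that split completely in all the relevant splitting fields remain invertible, and they have positive density. Is there a set $S$ of density zero for which $\Z[S^{-1}]$ is Diophantine in $\Q$?
\end{itemize}

\end{document}
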